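\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=.9in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\Ha}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\frakk}{\mathfrak k}
\newcommand{\frakp}{\mathfrak p}
\newcommand{\fraka}{\mathfrak a}
\newcommand{\T}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Lab}{\mathcal L}
\newcommand{\Hit}{\mathsf{Hit}}
\newcommand{\Area}{\mathsf{Area}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\Gtwosplit}{\mathsf G_2'}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
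\newtheorem{conjecture}[theorem]{Conjecture}

\title{Properness of the Labourie Map in Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a split real simple Lie group $G$, the Labourie map $\Lab$ sends a marked Riemann surface, equipped with holomorphic differentials of degrees at least three, to the holonomy of an equivariant minimal surface in $G/K$. This map is a diffeomorphism onto the Hitchin component in rank two, but injectivity fails in higher rank. We prove that $\Lab$ is nevertheless proper and of degree one for every exceptional $G$ and every classical $G$ of rank at most $8\cdot 10^6$. For these groups, the minimal surfaces of a Hitchin representation form a compact set, which is finite away from a locus of codimension two and generically has odd cardinality. The proof rests on a replacement for the Gauss--Bonnet inequality. If the limit cone of an Anosov representation lies within angle $\arccos\frac13$ of a suitable axis, then every closed minimal surface in the associated locally symmetric space satisfies $\Area\le C|\chi|$. Some such hypothesis is needed: in all large dimensions, we construct a projective Anosov surface group with infinitely many equivariant minimal surfaces, of unbounded area.
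\end{abstract}

\tableofcontents

\section{Introduction}

In rank two, holomorphic differentials give canonical coordinates on the Hitchin component. Each Hitchin representation into $\SL_3\R$, $\mathsf{Sp}_4\R$ or $\Gtwosplit$ has exactly one equivariant minimal surface in the symmetric space, and is thereby encoded by a Riemann surface with a cubic, quartic or sextic differential \cite{Lof01,Lab17}. On the complex plane, polynomial differentials of these three degrees give rise to polygons at infinity \cite{DW15,TW20,Eva22}. Evans \cite{Eva22} treated the last of the three groups, $\Gtwosplit$, and conjectured that the polygon determines the sextic differential.

We ask how much of the picture for closed surfaces survives once the rank exceeds two. Uniqueness does not, by the work of Sagman and Smillie \cite{SS22}. It was then unclear whether the minimal surfaces of a given Hitchin representation have bounded area, or whether a generic representation has only finitely many. We answer both questions positively in all ranks up to eight million, and show that the correspondence between differentials and representations is a proper map of degree one (cf.\ Theorems A, A').

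These results come from an a priori area bound for Anosov representations (cf.\ Theorems B, B'). The bound is false for some Anosov representations in large dimension (cf.\ Theorem C).

\subsection{Background}

Let $S$ be a closed oriented surface of genus $g\ge2$, with Teichm\"uller space $\T$. Let $G$ be a semisimple Lie group with symmetric space $\X=G/K$. By a \emph{minimal surface} of a representation $\rho:\pi_1S\to G$, we mean a point $\Sigma\in\T$ together with a weakly conformal, harmonic, $\rho$-equivariant map $f:\widetilde\Sigma\to\X$. Its area is measured on a fundamental domain.

Suppose that $G$ is split, simple and adjoint, and let $2=d_1<d_2\le\dots\le d_r$ be the degrees of its basic invariant polynomials. For each $\Sigma\in\T$, Hitchin \cite{Hit92} parametrized a component $\Hit(G)$ of the character variety by tuples $(q_{d_1},\dots,q_{d_r})$ of holomorphic differentials on $\Sigma$. The equivariant harmonic map is conformal exactly when the quadratic differential vanishes. Letting $\Sigma$ vary, one obtains a vector bundle $\Q\to\T$ and the \emph{Labourie map}
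\[
\Lab:\Q\longrightarrow\Hit(G),\qquad \Q_\Sigma=\bigoplus_{i=2}^rH^0(\mathcal K_\Sigma^{d_i}).
\]
This map commutes with the mapping class group, and $\Lab^{-1}(\rho)$ is the set of minimal surfaces of $\rho$. Labourie proved that $\Lab$ is surjective \cite{Lab08} and is a diffeomorphism when $r=2$ \cite{Lab17}. It is not injective when $r\ge3$ and $g\ge3$ \cite{SS22}.

When $\X$ has curvature at most $-1$, the Gauss equation bounds the area of a minimal surface by $2\pi|\chi(S)|$. In higher rank, the flats of $\X$ defeat this argument. For example, if a sextic differential is scaled by a large constant, the associated surface in $\Gtwosplit/K$ is nearly flat away from the zeros and has large area. An area bound must therefore use the global geometry of the representation.

\subsection{Main Results}

Our first result concerns the Labourie map.

\medskip\noindent
\textbf{Theorem A}: Let $G$ be an adjoint split real simple Lie group that is either exceptional, or classical of rank at most $8\cdot10^6$. Then in every genus $g\ge2$, the Labourie map $\Lab:\Q\to\Hit(G)$ is proper and has degree one.
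\medskip

The bound on the rank enters through a single inequality, $1+\frac12\log r<9$. We have not been able to remove it. Properness has the following consequences for counting minimal surfaces. Index and nondegeneracy refer to the energy function on $\T$, whose critical points are the minimal surfaces.

\medskip\noindent
\textbf{Theorem A'}: Let $G$ be as in Theorem A.
\begin{enumerate}
\item For every $\rho\in\Hit(G)$, the minimal surfaces of $\rho$ form a compact set, and only finitely many numbers occur as their areas.
\item Outside a subanalytic subset of $\Hit(G)$ of codimension at least two, $\rho$ has finitely many minimal surfaces.
\item On an open dense subset of full measure, all minimal surfaces of $\rho$ are nondegenerate, the number $N_k$ of those of index $k$ is finite and locally constant, and $\sum_k(-1)^kN_k=1$.
\item The set of $\rho$ with a single minimal surface, which is nondegenerate, is open. In particular, uniqueness holds on a neighborhood of $\Hit(\Gtwosplit)$ in $\Hit(\mathsf{SO}_0(3,4))$ and in $\Hit(\SL_7\R)$.
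\end{enumerate}

The underlying estimate applies to an Anosov representation $\rho:\Gamma\to G$ of any infinite hyperbolic group into any semisimple group. It involves a number $\kappa(\rho)\ge1$, which we call the \emph{aperture}. This is the secant of the angular radius of the limit cone of $\rho$, measured from the best axis compatible with the Anosov condition; see Definition \ref{Def:Aperture}.

\medskip\noindent
\textbf{Theorem B}: Let $\rho_0:\Gamma\to G$ be Anosov with $\kappa(\rho_0)<3$. There are a constant $C$ and a neighborhood $U$ of $\rho_0$ with the following property. For every $\rho\in U$, every closed Riemann surface $\Sigma$ of genus at least two, and every homomorphism $\vartheta:\pi_1\Sigma\to\Gamma$, each weakly conformal, harmonic, $(\rho\circ\vartheta)$-equivariant map $f:\widetilde\Sigma\to\X$ satisfies
\[
\Area(f)\le C\,|\chi(\Sigma)|.
\]

No stability is assumed of $f$, and $\vartheta$ need not be injective. Weyl chambers are narrow, so the hypothesis on the aperture is often automatic.

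\medskip\noindent
\textbf{Theorem B'}: The inequality $\kappa(\rho)<3$ holds for
\begin{itemize}
\item every Borel Anosov representation into a semisimple group of real rank at most $8$, or into a simple group of real rank at most $8\cdot10^6$;
\item every maximal representation of $\pi_1S$ into $\mathsf{Sp}_{2n}\R$ with $n\le8$;
\item every projective Anosov representation into $\SL_n\R$ with $n\le17$.
\end{itemize}

The last of these statements does need a restriction on the dimension, and so does the area bound itself.

\medskip\noindent
\textbf{Theorem C}: Let $S$ have genus three. For all sufficiently large $n$, there is a projective Anosov representation $\pi_1S\to\SL_n\R$ with a sequence of minimal surfaces whose areas tend to infinity.
\medskip

Here is where the number $3$ comes from. Pretend that an orbit of $\Gamma$ spans a tree in $\X$, and that $\pi$ is an equivariant retraction onto this tree. Consider the vector field $V(x)=-\log_x\pi(x)$, which points away from the tree. Its divergence along a $2$-plane with orthogonal projection $P$ is at least $2-\operatorname{tr}(PA)$, where the operator $A$ records the motion of $\pi(x)$. Since $\pi$ maps to a tree, $A$ has rank one, and so $\operatorname{tr}(PA)\le\frac12(\operatorname{tr}A+\|A\|)$. If $\pi$ is $1$-Lipschitz for a suitable Finsler metric, then $\operatorname{tr}A\le1$ and $\|A\|\le\kappa$. For $\kappa<3$ the divergence is then positive, which rules out closed minimal surfaces.

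An actual orbit only resembles a tree when seen from a basepoint. The field that we construct is therefore invariant only up to a bounded error, and this error accounts for the term $C|\chi(\Sigma)|$.

\subsection{Related Work}

The closest earlier result is due to Deb, Dhochak, Kumar and Prasad \cite{DDKP26}. They show that a generic Hitchin representation into $\mathsf{PSL}_n\R$ has a Morse energy function, and hence finitely many minimal surfaces below each level of area. They point out that their argument leaves open the possibility of infinitely many in total. Theorem A' excludes this in the stated ranks. In rank one, where area bounds are classical, Biswas, Guin and Kumar \cite{BGK26} prove generic finiteness for convex cocompact actions on the complex hyperbolic plane.

Labourie \cite{Lab08} proved that the energy is a proper function on $\T$, and Sagman and Smillie \cite{SS22} made this locally uniform in the representation. These results control the surfaces of least area. Theorem B supplies the missing control of all the other critical points. The first failure of uniqueness in higher Teichm\"uller theory was found by Markovi\'c \cite{Mar22}. The idea of passing from triply periodic minimal surfaces to surface group representations, which we use for Theorem C, comes from \cite{MSS22,SS22}. There the representation varies, whereas we keep it fixed and apply Dehn twists.

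Several of our tools are known. Kapovich and Leeb \cite{KL18} studied Anosov subgroups through invariant Finsler metrics and showed that they are coarse retracts. Dey and Kapovich \cite{DK22} proved that their orbits are Gromov hyperbolic in these metrics. Lemma \ref{Lem:Centers} is an equivariant form of the principle that hyperbolic spaces are nearly injective \cite{Lan13}. Lemma \ref{Lem:Log} is Bhatia's exponential metric increasing property \cite{Bha03}, written for a general symmetric space.

\subsection{Outline}

Section \ref{Sec:Background} collects facts on Finsler metrics, Anosov representations and the energy function. Section \ref{Sec:Retraction} constructs the retraction, and Section \ref{Sec:Field} turns it into a vector field. Theorem B is proved in Section \ref{Sec:Area}, and Theorems A and A' are deduced in Section \ref{Sec:Proper}. Section \ref{Sec:Example}, which does not depend on Sections \ref{Sec:Retraction}--\ref{Sec:Proper}, contains the proof of Theorem C. The computation behind Theorem B' is in Appendix \ref{App:Chambers}.

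\section{Background Material}\label{Sec:Background}

Throughout, $G$ is a connected semisimple Lie group with finite center and no compact factors. We write $\g=\frakk\oplus\frakp$ for a Cartan decomposition, $o\in\X$ for the corresponding point, and $\fraka^+\subset\frakp=T_o\X$ for a closed Weyl chamber. We fix an invariant Riemannian metric on $\X$, with distance $d$.

\subsection{Finsler Metrics on $\X$}

Let $\log_x:\X\to T_x\X$ be the inverse of the exponential map. Since $\X$ is nonpositively curved,
\begin{equation}\label{Eq:Comparison}
|\log_xy-\log_xy'|\le d(y,y')\qquad\text{and}\qquad\langle\nabla_v(-\log_xy),v\rangle\ge|v|^2.
\end{equation}
The derivative in the second inequality is taken in $x$, with $y$ fixed.

The $G$-orbit of a tangent vector $v$ meets $\fraka^+$ in a single point $v^+$. The Cartan projection of $h\in G$ is $\mu(h):=(\log_oho)^+$. Kostant's convexity theorem \cite{Kos73} gives
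\begin{equation}\label{Eq:Kostant}
\langle v,w\rangle\le\langle v^+,w^+\rangle\qquad\text{for }v,w\in\frakp.
\end{equation}
We call a unit vector $\xi\in\fraka^+$ an \emph{axis} when $(-\xi)^+=\xi$. Given an axis, set
\[
\|v\|_\xi:=\langle\xi,v^+\rangle,\qquad d_\xi(x,y):=\|\log_xy\|_\xi.
\]
By \eqref{Eq:Kostant}, we have $\|v\|_\xi=\max_{k\in K}\langle\Ad_k\xi,v\rangle$ on $\frakp$. Thus $\|\cdot\|_\xi$ is a $G$-invariant seminorm on the tangent spaces, and $\|v\|_\xi\le|v|$.

\begin{lemma}[The Logarithm Contracts]\label{Lem:Log}
For all $x,y,y'\in\X$, we have $\|\log_xy-\log_xy'\|_\xi\le d_\xi(y,y')$. In particular, $d_\xi$ is a pseudo-metric.
\end{lemma}

\begin{proof}
Take $x=o$. After parallel transport to $\frakp$, the differential of $\log_o$ at $\exp(v)o$ is the operator $T=\ad v/\sinh(\ad v)$. The function $s/\sinh s$ is the Fourier transform of the probability measure $dm=\frac\pi4\operatorname{sech}^2(\frac{\pi t}2)\,dt$. Hence, for $w\in\frakp$,
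\[
Tw=\int_\R e^{it\ad v}w\;dm(t).
\]
Each $e^{it\ad v}$ belongs to the compact group of inner automorphisms of $\frakk\oplus i\frakp$. For a compatible ordering of the roots, $\fraka^+$ lies in a closed Weyl chamber of $\g^\C$. The inequality \eqref{Eq:Kostant} for $\g^\C$ therefore gives $\langle\Ad_k\xi,e^{it\ad v}w\rangle\le\langle\xi,w^+\rangle$ for all $k\in K$. It follows that $\|Tw\|_\xi\le\|w\|_\xi$. Integrating along the geodesic from $y$ to $y'$ proves the inequality, and the triangle inequality for $d_\xi$ follows from it.
\end{proof}

\subsection{Anosov Representations and their Aperture}

Let $\Gamma$ be an infinite hyperbolic group with word length $|\cdot|$. Let $\Theta$ be a nonempty set of simple roots, invariant under the opposition involution. A representation $\rho:\Gamma\to G$ is \emph{$\Theta$-Anosov} when there is $c\ge1$ with
\begin{equation}\label{Eq:Anosov}
\alpha(\mu(\rho(\gamma)))\ge c^{-1}|\gamma|-c\qquad\text{for all }\alpha\in\Theta,\ \gamma\in\Gamma.
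\end{equation}
This condition is open, and $c$ can be chosen uniformly on a neighborhood of $\rho$ \cite{GW12,KLP14}. \emph{Borel Anosov} means that $\Theta$ contains every simple root. For $\SL_n\R$, \emph{projective Anosov} means that $\Theta$ consists of the first and last simple roots. Hitchin representations are Borel Anosov \cite{Lab06,FG06,GLW21}.

\begin{definition}\label{Def:Aperture}
An axis $\xi$ is \textbf{adapted} to $\Theta$ when $\alpha(\xi)=0$ for all simple roots $\alpha\notin\Theta$. The \textbf{aperture} of a $\Theta$-Anosov representation is
\[
\kappa(\rho):=\inf_{\xi\text{ adapted}}\ \limsup_{|\gamma|\to\infty}\ \frac{|\mu(\rho(\gamma))|}{\langle\xi,\mu(\rho(\gamma))\rangle}.
\]
\end{definition}

When an element $s\in\Gamma$ appears as an argument of $d$ or $d_\xi$, it stands for the point $\rho(s)o$.

\begin{proposition}[Geometry of the Orbit]\label{Prop:Orbit}
Let $\rho_0$ be $\Theta$-Anosov and let $\kappa>\kappa(\rho_0)$. There are an axis $\xi$, a constant $c\ge1$ and a neighborhood $U$ of $\rho_0$ such that the following hold for all $\rho\in U$, all $s,t\in\Gamma$, and every vertex $m$ of a word geodesic from $s$ to $t$:
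\begin{enumerate}
\item $c^{-1}|s^{-1}t|-c\le d_\xi(s,t)\le d(s,t)\le c\,|s^{-1}t|$;
\item $d_\xi(s,t)\ge d_\xi(s,m)+d_\xi(m,t)-c$;
\item $d(s,t)\le\kappa\,d_\xi(s,t)+c$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose an adapted axis $\xi$ for which the limit superior in Definition \ref{Def:Aperture} is less than $\kappa$. Choose a relatively compact neighborhood $U$ on which \eqref{Eq:Anosov} is uniform. The functional $\langle\xi,\cdot\rangle$ is a nonnegative combination of the fundamental weights $\omega_\alpha$ with $\alpha\in\Theta$. On $\fraka^+$, each $\omega_\alpha$ dominates a positive multiple of $\alpha$. This gives (1).

For each $\alpha\in\Theta$, there is a linear representation $\tau$ of $G$ for which $\log\|\tau(h)\|$ is a positive multiple of $\omega_\alpha(\mu(h))$, and for which the ratio of the first two singular values of $\tau(h)$ is $e^{\alpha(\mu(h))}$; see \cite[Section 8]{BPS19}. Put $A=\tau\rho(s^{-1}m)$ and $B=\tau\rho(m^{-1}t)$. By \cite[Lemma 2.5]{BPS19}, once both words are long enough, the top singular direction in the image of $B$ makes an angle at least $\beta>0$ with the least expanded hyperplane of $A$. The angle $\beta$ and the required length depend only on \eqref{Eq:Anosov} and on a bound for the generators. Hence $\|AB\|\ge\sin\beta\,\|A\|\|B\|$. If one of the words is short, a similar inequality is immediate. Taking logarithms and summing over $\alpha$ gives (2).

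Let $c$ be a constant for (1) and (2). For $M$ large, $\rho_0$ satisfies $d(e,\gamma)<\kappa\,(d_\xi(e,\gamma)-c)$ whenever $|\gamma|=M$. These finitely many inequalities persist on $U$ after we shrink it. Cut a geodesic from $s$ to $t$ into pieces of length $M$ and one shorter piece. Summing over the pieces and using (2), we find $d(s,t)\le\kappa\,d_\xi(s,t)+cM$. Enlarging $c$ gives (3).
\end{proof}

\subsection{The Energy Function}\label{Sec:Energy}

Let $G$ be adjoint, split and simple. For $\rho\in\Hit(G)$ and $\Sigma\in\T$, there is a unique $\rho$-equivariant harmonic map $f:\widetilde\Sigma\to\X$ \cite{Cor88}. We denote its energy by $E_\rho(\Sigma):=\frac12\int_\Sigma|df|^2$. This is a real analytic function of $(\Sigma,\rho)$ \cite{Sle22}. Its differential in $\Sigma$ is a constant multiple of the Hopf differential of $f$. Thus the critical points of $E_\rho$ are the minimal surfaces of $\rho$, and the critical values are their areas.

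For fixed $\Sigma$, the Hopf differential is one of Hitchin's coordinates on $\Hit(G)$. Consequently, the equation $dE_\rho(\Sigma)=0$ cuts out transversally a closed analytic submanifold of $\T\times\Hit(G)$, whose dimension is that of $\Hit(G)$. Hitchin's parametrization identifies this submanifold with $\Q$, and $\Lab$ with the projection to $\Hit(G)$. The kernel of $d\Lab$ at $(\Sigma,\rho)$ is then the kernel of the Hessian of $E_\rho$ at $\Sigma$. We refer to \cite{Lab08,CTW25} and \cite[Section 3]{DDKP26} for these facts.

\section{A Coarse Retraction onto the Orbit}\label{Sec:Retraction}

In this section, we map $\X$ to the orbit of $\Gamma$ while increasing $d_\xi$ by at most an additive constant. We then show that points of the orbit can be moved towards a basepoint in a way that is almost locally constant.

Until the end of Section \ref{Sec:Area}, we fix $\rho$, $\xi$, $c$ and $\kappa$ satisfying (1)--(3) of Proposition \ref{Prop:Orbit}. All constants, including those implicit in $O(\cdot)$, depend only on $\X$, $\Gamma$, $c$ and $\kappa$.

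\subsection{Centers}

For $x\in\X$, define a function on $\Gamma$ by
\[
F_x(s):=\sup_{t\in\Gamma}\big(d_\xi(s,t)-d_\xi(x,t)\big).
\]
The triangle inequality gives $-d_\xi(x,e)\le F_x(s)\le d_\xi(x,s)$, as well as $|F_x-F_{x'}|\le d_\xi(x,x')$. We call $m\in\Gamma$ a \emph{center} of $x$ when $F_x(m)\le\inf F_x+1$. Every point has a center. If $m$ is a center of $x$, then $\gamma m$ is a center of $\rho(\gamma)x$.

\begin{lemma}[Centers Move at Unit Speed]\label{Lem:Centers}
If $m$ and $m'$ are centers of $x$ and $x'$, then
\[
d_\xi(m,m')\le d_\xi(x,x')+O(1).
\]
\end{lemma}

\begin{proof}
We claim that for all $s\in\Gamma$,
\begin{equation}\label{Eq:Growth}
F_x(s)\ge F_x(m)+d_\xi(m,s)-O(1).
\end{equation}
Geodesic triangles in $\Gamma$ are thin. By Proposition \ref{Prop:Orbit}, there is thus a constant $c_1$ such that, for every $t\in\Gamma$ and every vertex $n$ of a geodesic from $m$ to $s$, at least one of the following holds:
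\[
\text{(a)}\ \ d_\xi(m,t)\ge d_\xi(m,n)+d_\xi(n,t)-c_1,\qquad
\text{(b)}\ \ d_\xi(s,t)\ge d_\xi(s,n)+d_\xi(n,t)-c_1.
\]
If $d_\xi(m,s)\le c_1+3$, then \eqref{Eq:Growth} follows from $F_x(s)\ge F_x(m)-1$. Otherwise, let $n$ be the first vertex with $d_\xi(m,n)\ge c_1+3$, so that $d_\xi(m,n)=O(1)$. Choose $t$ with
\[
d_\xi(n,t)-d_\xi(x,t)\ge F_x(n)-1\ge F_x(m)-2.
\]
Alternative (a) would give $F_x(m)\ge d_\xi(m,t)-d_\xi(x,t)\ge F_x(m)+1$. Hence (b) holds, and $F_x(s)\ge d_\xi(s,n)-c_1+F_x(m)-2$. This proves the claim.

Apply \eqref{Eq:Growth} to $x$ with $s=m'$, and to $x'$ with $s=m$. The sum of the two inequalities reads
\[
2d_\xi(m,m')\le(F_x-F_{x'})(m')+(F_{x'}-F_x)(m)+O(1)\le2d_\xi(x,x')+O(1).\qedhere
\]
\end{proof}

\subsection{A Hyperbolic Model}

We need a model of $\Gamma$ in which geodesics converge exponentially. By a theorem of Bonk and Schramm \cite{BS00}, there is a quasi-isometry $\iota$ from $\Gamma$ to a closed convex subset $Z$ of some real hyperbolic space. For a closed surface group, one can take $Z=\Ha^2$. Let $d_Z$ denote the hyperbolic distance.

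\begin{lemma}[Lipschitz Retraction]\label{Lem:Model}
There are $O(1)$-Lipschitz maps $q:\X\to Z$ and $\phi:Z\to\X$, and a constant $a>0$, such that:
\begin{enumerate}
\item $d_\xi(\phi q(x),\phi q(x'))\le d_\xi(x,x')+O(1)$ for all $x,x'\in\X$;
\item $d(\phi q(\rho(\gamma)x),\,\rho(\gamma)\phi q(x))=O(1)$ for all $x\in\X$ and $\gamma\in\Gamma$;
\item $d_\xi(\phi z,\phi z')\ge a\,d_Z(z,z')-O(1)$ and $d(\phi z,\phi z')\le\kappa\,d_\xi(\phi z,\phi z')+O(1)$ for all $z,z'\in Z$;
\item $d_\xi(\phi z,\phi z'')=d_\xi(\phi z,\phi z')+d_\xi(\phi z',\phi z'')+O(1)$ whenever $z'$ lies on the segment $[z,z'']$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a center $p(x)$ for each $x\in\X$, and let $\iota'$ be a coarse inverse of $\iota$. By Lemma \ref{Lem:Centers} and Proposition \ref{Prop:Orbit}(1), the maps $x\mapsto\iota(p(x))$ and $z\mapsto\rho(\iota'(z))o$ are coarsely Lipschitz.

Each of them is within distance $O(1)$ of an $O(1)$-Lipschitz map. To see this, take a maximal $1$-separated subset of the source. The balls of radius $2$ about its points have bounded overlap and support a uniformly Lipschitz partition of unity. Use this partition to form barycenters of the values at the chosen points. The target is a complete CAT(0) space, so barycenters are $1$-Lipschitz for the Wasserstein distance \cite{Stu03}.

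Call the resulting maps $q$ and $\phi$. Then $\phi q(x)$ is within $O(1)$ of $\rho(p(x))o$, so Lemma \ref{Lem:Centers} gives (1). It also gives (2), because $p(\rho(\gamma)x)$ and $\gamma p(x)$ are centers of the same point. Statements (3) and (4) follow from Proposition \ref{Prop:Orbit}, since $\iota'$ takes each segment of $Z$ into a bounded neighborhood of a word geodesic with the corresponding endpoints.
\end{proof}

Fix a basepoint $z_0\in Z$. For $z\in Z$, write $|z|:=d_Z(z_0,z)$, and let $c_z:[0,|z|]\to Z$ be the unit speed segment from $z_0$ to $z$. We define the \emph{height} of $z$ as
\[
u(z):=d_\xi(\phi z_0,\phi z).
\]
This function is $O(1)$-Lipschitz. By Lemma \ref{Lem:Model}, for $0\le s\le s'\le|z|$ we have
\begin{equation}\label{Eq:Height}
u(c_z(s'))-u(c_z(s))=d_\xi\big(\phi c_z(s),\phi c_z(s')\big)+O(1)\ \ge\ a(s'-s)-O(1).
\end{equation}
We next select a point of height about $h$ on the segment $c_z$. Put $\omega(t):=\min\{1,\max\{0,t\}\}$ and define
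\[
\pi_h(z):=c_z(s_h(z)),\qquad s_h(z):=\int_0^{|z|}\omega\big(h-u(c_z(s))\big)\,ds.
\]
Note that $\pi_h\equiv z_0$ when $h\le0$.

\begin{lemma}[Projection to a Level]\label{Lem:Level}
There is a constant $C_0$ with the following property. If $h\ge0$, $L\ge C_0$ and $u(z)\ge h+L$, then $u(\pi_h(z))=h+O(1)$, and $\pi_h$ is $C_0e^{-L/C_0}$-Lipschitz on a neighborhood of $z$.
\end{lemma}

\begin{proof}
Choose $s_*$ with $u(c_z(s_*))=h$. By \eqref{Eq:Height}, there is $R=O(1)$ such that $u(c_z(s))\le h-2$ for $s\le s_*-R$ and $u(c_z(s))\ge h+1$ for $s\ge s_*+R$. As $u$ is Lipschitz, we also have $|z|-s_*\ge L/C_1$ for some constant $C_1$. We take $C_0$ so large that $L/C_1>R+2$.

For $z'$ close to $z$, the integrand defining $s_h(z')$ equals $1$ for $s\le s_*-R$ and equals $0$ for $s\ge s_*+R$. Hence $|s_h(z')-s_*|\le R$, which gives the first statement.

Now fix $s\ge0$ with $|s-s_*|\le R$. In hyperbolic polar coordinates, the differential of $z'\mapsto c_{z'}(s)$ has norm at most $\sinh s/\sinh|z'|\le e^{s-|z'|}$. Near $z$, this is $O(e^{-L/C_1})$. Only an interval of length $2R$ contributes to the variation of $s_h$. Therefore $s_h$ is $O(e^{-L/C_1})$-Lipschitz near $z$, and so is $\pi_h$.
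\end{proof}

\section{An Almost Invariant Vector Field}\label{Sec:Field}

In this section, we construct a vector field on $\X$ that increases the area of every surface and is invariant under $\Gamma$ up to a bounded error. This is the only place where the aperture is required to be less than $3$.

Let $f$ be a smooth weakly conformal map from a Riemannian surface to $\X$, and let $e_1,e_2$ be an orthonormal frame on the surface. We write $\lambda:=|df(e_1)|=|df(e_2)|$. For a locally Lipschitz section $W$ of $f^*T\X$, the quantity
\[
\langle\nabla W,df\rangle:=\sum_{i=1}^2\langle\nabla_{e_i}W,df(e_i)\rangle
\]
is defined almost everywhere.

\begin{proposition}[Expanding Vector Field]\label{Prop:Field}
Suppose $\kappa<3$ and set $\delta:=(3-\kappa)/4$. There are a locally Lipschitz vector field $V$ on $\X$ and a constant $B$ such that:
\begin{enumerate}
\item $|\rho(\gamma)_*V-V|\le B$ on $\X$ for every $\gamma\in\Gamma$;
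\item $\langle\nabla(V\circ f),df\rangle\ge\delta\lambda^2$ almost everywhere, for every smooth weakly conformal map $f$.
\end{enumerate}
\end{proposition}

\begin{proof}
The construction depends on a large number $L\ge C_0$, which is chosen at the end. Implicit constants do not depend on $L$.

\emph{Step 1: Definition of $V$.} By Lemma \ref{Lem:Model}(1), we have $|uq(x)-uq(x')|\le d_\xi(x,x')+O(1)$. Hence the nonnegative function
\[
r(x):=\inf_{x'\in\X}\big(uq(x')+d_\xi(x,x')\big)
\]
is exactly $1$-Lipschitz for $d_\xi$ and satisfies $uq-O(1)\le r\le uq$. For each integer $k\ge0$, define a map $y_k:\X\to\X$ by
\[
y_k:=\phi\circ\pi_{(k-3)L}\circ q.
\]
For $k\le3$, this map is constant. For $k>3$, Lemma \ref{Lem:Level} applies to $q(x)$ whenever $r(x)>(k-2)L$. In all cases,
\begin{equation}\label{Eq:Slow}
y_k\text{ is locally }O(e^{-L/C_0})\text{-Lipschitz on }\{r>(k-2)L\}.
\end{equation}
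On the slab $\{kL\le r\le(k+1)L\}$, put $\tau:=r/L-k$ and
\begin{equation}\label{Eq:V}
V(x):=-(1-\tau(x))\log_xy_k(x)-\tau(x)\log_xy_{k+1}(x).
\end{equation}
The formulas for adjacent slabs agree on their intersection, and $V$ is locally Lipschitz.

\emph{Step 2: Almost invariance.} Let $x$ lie in the $k$-th slab and put $z=q(x)$. The points $\pi_{(k-3)L}(z)$ and $\pi_{(k-2)L}(z)$ lie on the segment $c_z$. By Lemma \ref{Lem:Level}, their heights differ from each other by at most $L+O(1)$, and from $u(z)$ by at most $4L+O(1)$. From \eqref{Eq:Height} and Lemma \ref{Lem:Model}(3), we obtain
\begin{equation}\label{Eq:Chord}
d_\xi(y_k(x),y_{k+1}(x))\le L+O(1),\qquad d(y_k(x),y_{k+1}(x))\le\kappa L+O(1).
\end{equation}
For the same reason, $y_k(x)$ and $y_{k+1}(x)$ are within distance $O(L)$ of $\phi q(x)$. By \eqref{Eq:Comparison},
\[
|V(x)+\log_x\phi q(x)|=O(L).
\]
Lemma \ref{Lem:Model}(2) now yields statement (1), with $B=O(L)$.

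\emph{Step 3: The divergence.} The maps $r\circ f$ and $y_k\circ f$ are locally Lipschitz where they are used, so they are differentiable almost everywhere. Moreover, $d(r\circ f)=0$ almost everywhere on the set $\{r\circ f\in L\Z\}$. We work at a point where these statements hold. If $\lambda=0$, there is nothing to prove. Otherwise we rescale the metric of the surface so that $\lambda=1$ at this point.

Let $x$ be the image of the point, and let $P$ be the orthogonal projection of $T_x\X$ onto the image of $df$. Since $r$ is $1$-Lipschitz for $d_\xi$, we have $|d(r\circ f)(e)|\le\|df(e)\|_\xi$ for every tangent vector $e$. By the Hahn--Banach theorem, there is $\zeta\in T_x\X$ with
\[
d(r\circ f)=\langle\zeta,df(\cdot)\rangle\qquad\text{and}\qquad|\langle\zeta,v\rangle|\le\|v\|_\xi\le|v|\quad\text{for all }v\in T_x\X.
\]
We take $\zeta=0$ if $r(x)\in L\Z$. In that case the interpolation coefficients have zero derivative, so the change of formula between slabs does not affect the calculation below. With $x$ in the $k$-th slab, set
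\[
w:=\frac1L\big(\log_xy_{k+1}(x)-\log_xy_k(x)\big).
\]
Lemma \ref{Lem:Log}, \eqref{Eq:Comparison} and \eqref{Eq:Chord} give
\[
\|w\|_\xi\le1+O(1/L),\qquad|w|\le\kappa+O(1/L).
\]

Differentiating \eqref{Eq:V} along $f$ produces three kinds of terms. Moving the base point of the logarithms contributes at least $2$ to $\langle\nabla(V\circ f),df\rangle$, by \eqref{Eq:Comparison}. Moving $y_k$ and $y_{k+1}$ contributes $O(e^{-L/C_0})$, by \eqref{Eq:Comparison} and \eqref{Eq:Slow}. Varying $\tau$ contributes
\[
-\sum_{i=1}^2\langle\zeta,df(e_i)\rangle\langle w,df(e_i)\rangle=-\langle\zeta,Pw\rangle.
\]
The reflection $2P-\mathrm{id}$ preserves the Riemannian norm. Hence
\[
\langle\zeta,Pw\rangle=\tfrac12\langle\zeta,w\rangle+\tfrac12\langle\zeta,(2P-\mathrm{id})w\rangle\le\tfrac12\|w\|_\xi+\tfrac12|w|\le\frac{1+\kappa}2+O(1/L).
\]
Adding the three contributions, we find
\[
\langle\nabla(V\circ f),df\rangle\ge\frac{3-\kappa}2-O(1/L).
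\]
Statement (2) follows on fixing $L$ large enough.
\end{proof}

\section{The Area Bound}\label{Sec:Area}

We now average the translates of $V$ along a minimal surface. The averaging is done at the scale of the \emph{hyperbolic} metric of the surface, whose area is known, rather than that of the induced metric.

\begin{proof}[Proof of Theorem B]
Choose $\kappa$ with $\kappa(\rho_0)<\kappa<3$, and let $U$ be given by Proposition \ref{Prop:Orbit}. For $\rho\in U$, let $V$, $B$ and $\delta$ be given by Proposition \ref{Prop:Field}. The constants $B$ and $\delta$ do not depend on $\rho\in U$.

Let $f$ be as in the statement, and identify $\widetilde\Sigma$ with $\Ha^2$. For $\gamma\in\pi_1\Sigma$, define a section of $f^*T\X$ by $V_\gamma:=\big(\rho(\vartheta\gamma)_*V\big)\circ f$. Applying Proposition \ref{Prop:Field} to the map $\rho(\vartheta\gamma)^{-1}\circ f$, we get
\[
|V_\gamma-V_e|\le B,\qquad\langle\nabla V_\gamma,df\rangle\ge\delta\lambda^2\quad\text{almost everywhere}.
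\]
Let $\mathcal F\subset\Ha^2$ be a compact fundamental polygon, and let $D(z)$ be the disc of radius $1$ about $z$. The functions
\[
\psi_\gamma(z):=\frac{\Area(D(z)\cap\gamma\mathcal F)}{\Area(D(z))}
\]
form a locally finite partition of unity, and $\psi_{\gamma'\gamma}(\gamma'z)=\psi_\gamma(z)$. The sum $\sum_\gamma|\psi_\gamma(z)-\psi_\gamma(z')|$ is at most the relative area of the symmetric difference of $D(z)$ and $D(z')$. Hence the $\psi_\gamma$ are Lipschitz, and $\sum_\gamma|d\psi_\gamma(e_i)|\le c_0$ almost everywhere, for an absolute constant $c_0$.

The section $W:=\sum_\gamma\psi_\gamma V_\gamma$ is locally Lipschitz and equivariant, so it descends to $\Sigma$. Since $\sum_\gamma d\psi_\gamma=0$,
\[
\langle\nabla W,df\rangle=\sum_\gamma\psi_\gamma\langle\nabla V_\gamma,df\rangle+\sum_{\gamma,i}d\psi_\gamma(e_i)\,\langle V_\gamma-V_e,df(e_i)\rangle\ \ge\ \delta\lambda^2-2c_0B\lambda.
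\]
The left side integrates to zero over $\Sigma$, because $f$ is harmonic. Now $\int_\Sigma\lambda^2=\Area(f)$, while the hyperbolic area of $\Sigma$ is $2\pi|\chi(\Sigma)|$. By the Cauchy--Schwarz inequality,
\[
\delta\,\Area(f)\le2c_0B\int_\Sigma\lambda\le2c_0B\sqrt{2\pi|\chi(\Sigma)|\,\Area(f)}.
\]
The theorem follows with $C=8\pi(c_0B/\delta)^2$.
\end{proof}

\section{Properness of the Labourie Map}\label{Sec:Proper}

In this section, we combine the area bound with Labourie's properness of the energy. We first give a statement that holds in every rank.

\begin{theorem}[Properness]\label{Thm:Proper}
Let $G$ be any adjoint split real simple Lie group. The set $\{\rho\in\Hit(G):\kappa(\rho)<3\}$ is open, and $\Lab$ is proper over it.
\end{theorem}

\begin{proof}
Openness follows from Proposition \ref{Prop:Orbit}(3). Let $(\Sigma_k,\rho_k)\in\Q$ be a sequence with $\rho_k\to\rho$ and $\kappa(\rho)<3$. We choose representatives that converge as homomorphisms. By Theorem B with $\vartheta=\mathrm{id}$, the energies $E_k:=E_{\rho_k}(\Sigma_k)$ are bounded.

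Let $f_k$ be the corresponding harmonic map. The conformal metric defined by $|df_k|^2$ has area $2E_k$. In this metric, every loop in the class of a simple closed curve $\gamma$ is at least as long as the translation length $\ell_k(\gamma)$ of $\rho_k(\gamma)$. Thus the extremal length satisfies
\[
\Ext_{\Sigma_k}(\gamma)\ge\frac{\ell_k(\gamma)^2}{2E_k}.
\]
Fix $\Sigma_*\in\T$. By Proposition \ref{Prop:Orbit}(1), $\ell_k(\gamma)$ is bounded below by a uniform multiple of the hyperbolic length of $\gamma$ on $\Sigma_*$. For simple curves, that length is comparable to $\Ext_{\Sigma_*}(\gamma)^{1/2}$. Hence the ratios $\Ext_{\Sigma_*}(\gamma)/\Ext_{\Sigma_k}(\gamma)$ are bounded independently of $\gamma$ and $k$.

By Kerckhoff's formula \cite{Ker80}, the Teichm\"uller distance from $\Sigma_*$ to $\Sigma_k$ is half the logarithm of the supremum of these ratios. So $\Sigma_k$ has a convergent subsequence. As $\Q$ is closed in $\T\times\Hit(G)$, the proof is complete.
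\end{proof}

\begin{proof}[Proof of Theorem A]
By Theorem B', every Hitchin representation into $G$ has aperture less than $3$. Thus $\Lab$ is a proper map between contractible manifolds of the same dimension, and it has a degree.

We compute the degree at a Fuchsian representation $\rho$. Its harmonic maps land in a totally geodesic hyperbolic plane, so $E_\rho$ is a multiple of the energy of harmonic maps to a fixed hyperbolic surface. That function has a single critical point, which is nondegenerate \cite{Tro92}. Hence $\rho$ is a regular value of $\Lab$ with one preimage. With the appropriate orientations, the degree is one.
\end{proof}

\begin{proof}[Proof of Theorem A']
We use the basic properties of subanalytic sets, for which see \cite{DM96}.

(1) The fiber $\Lab^{-1}(\rho)$ is a compact real analytic set. It therefore has finitely many components, each connected by piecewise smooth paths. Since $dE_\rho=0$ on the fiber, $E_\rho$ is constant on each component.

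(2) Let $\mathcal C\subset\Q$ be the critical locus of $\Lab$. The manifold $\Q$ is connected and contains a regular point, so $\mathcal C$ is an analytic subset of positive codimension. Since $\Lab$ is proper, the set $\mathcal B$ of those $\rho$ for which $\mathcal C\cap\Lab^{-1}(\rho)$ has positive dimension is subanalytic, and
\[
\dim\mathcal B\le\dim\mathcal C-1\le\dim\Hit(G)-2.
\]
An infinite fiber, being compact and analytic, contains an arc. The points of this arc are not isolated in the fiber, so they belong to $\mathcal C$. Thus every infinite fiber lies over $\mathcal B$.

(3) The set $\Lab(\mathcal C)$ is closed by properness and has measure zero by Sard's theorem. Over its complement, $\Lab$ is a proper local diffeomorphism, and hence a finite covering of each component. The index is locally constant along each sheet. For $\rho\notin\Lab(\mathcal C)$, the function $E_\rho\ge0$ is a proper Morse function on the contractible manifold $\T$, with finitely many critical points. Morse theory gives $\sum_k(-1)^kN_k=1$.

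(4) The set in question is the union of those components of $\Hit(G)\setminus\Lab(\mathcal C)$ over which the covering has one sheet, so it is open. The inclusions $\Gtwosplit<\mathsf{SO}_0(3,4)<\SL_7\R$ preserve Hitchin representations and induce totally geodesic embeddings of symmetric spaces. They therefore only rescale $E_\rho$. The Labourie map of $\Gtwosplit$ is a diffeomorphism \cite{Lab17}. Hence, for $\rho\in\Hit(\Gtwosplit)$, the function $E_\rho$ has one critical point, and it is nondegenerate.
\end{proof}

\section{Minimal Surfaces of Unbounded Area}\label{Sec:Example}

We now prove Theorem C. The representation is the sum of a Fuchsian representation and many small characters. The Fuchsian summand makes it Anosov, while the characters carry most of the energy.

Let $S\subset\R^3/\Z^3$ be the Schwarz P surface. This is an embedded minimal surface of genus three, and we denote its conformal structure by $\Sigma_P\in\T$. We use two of its properties.
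\begin{itemize}
\item In its standard position, $S$ meets each torus $\{x_i=0\}$ orthogonally in one simple closed curve $\gamma_i$, and the three curves $\gamma_i$ are disjoint.
\item Every normal Jacobi field of $S$ comes from a translation \cite{Ros92,ES18}.
\end{itemize}
Set $b_i:=[dx_i]\in H^1(S,\R)$. These classes are linearly independent, and $b_i$ is Poincar\'e dual to $\pm\gamma_i$. For a class $b$, let $\|b\|_\Sigma$ be the $L^2$ norm of its harmonic representative on $\Sigma$.

\begin{lemma}[The Model Critical Point]\label{Lem:Schwarz}
The function $H(\Sigma):=\sum_{i=1}^3\|b_i\|_\Sigma^2$ has a nondegenerate critical point at $\Sigma_P$.
\end{lemma}

\begin{proof}
The number $H(\Sigma)$ is twice the energy of a harmonic map $\Sigma\to\R^3/\Z^3$ homotopic to the inclusion. The inclusion is conformal and harmonic on $\Sigma_P$, so this point is critical.

Let $J_t$ be a smooth path of complex structures through $\Sigma_P$, whose velocity in $\T$ lies in the kernel of the Hessian. Let $h_t$ be a smooth family of corresponding harmonic maps, with $h_0$ the inclusion. The Hopf differential of $h_t$ represents $dH$, so it is $O(t^2)$. The conformal structure induced by $h_t$ is therefore $J_t+O(t^2)$, and the mean curvature of $h_t$ is $O(t^2)$.

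It follows that the normal part of $\dot h_0$ is a Jacobi field. After composing with translations, we may assume that $\dot h_0$ is tangent to $S$. Then $\dot J_0$ is a Lie derivative of $J_0$, and the velocity in $\T$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem C]
Choose $a_1,a_2,a_3\in H^1(S,\R)$ with $a_i(\gamma_k)=\delta_{ik}$, and a Fuchsian representation $j:\pi_1S\to\SL_2\R$. Write $n=2+6m+l$ with $0\le l<6$, and define
\[
\rho:=j\ \oplus\ \bigoplus_{i=1}^3\big(e^{\varepsilon a_i}\oplus e^{-\varepsilon a_i}\big)^{\oplus m}\ \oplus\ \mathbf 1^{\oplus l}.
\]
The function $\log\|j(\gamma)\|$ grows at least linearly in $|\gamma|$, and each $|a_i(\gamma)|$ grows at most linearly. We may therefore fix $\varepsilon>0$, independently of $n$, so that $\rho$ is projective Anosov.

The representation $\rho$ preserves a totally geodesic copy of $\Ha^2\times\R^3$. We normalize the metric of $\X$ by the trace form. The equivariant harmonic maps into this product then have energy
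\[
E_\rho(\Sigma)=E_j(\Sigma)+m\varepsilon^2\sum_{i=1}^3\|a_i\|_\Sigma^2,
\]
where $E_j$ does not depend on $n$. At a critical point of $E_\rho$, the Hopf differential vanishes and we obtain a minimal surface.

Let $\varphi$ be the product of the Dehn twists about $\gamma_1,\gamma_2,\gamma_3$. Since these curves are disjoint, $(\varphi^N)^*a_i=a_i\pm Nb_i$. Hence
\[
H_N:=\frac{E_{\rho\circ\varphi_*^N}}{m\varepsilon^2N^2}=\sum_{i=1}^3\Big\|b_i\pm\frac{a_i}N\Big\|^2+\frac{E_{j\circ\varphi_*^N}}{m\varepsilon^2N^2}.
\]
Fix a closed coordinate ball $\mathcal D\subset\T$ about $\Sigma_P$ that contains no other critical point of $H$. The class $\varphi^N$ is represented by a diffeomorphism whose Lipschitz constant grows linearly in $N$. Thus $E_{j\circ\varphi_*^N}\le C_2N^2$ on $\mathcal D$, for a constant $C_2$. Energy is distorted by at most the dilatation of a quasiconformal map, so every energy function satisfies $\|dE\|\le2E$ in the Teichm\"uller metric. Consequently,
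\[
\sup_{\mathcal D}\|dH_N-dH\|\le\frac{C_3}N+\frac{2C_2}{m\varepsilon^2},
\]
where $C_2$ and $C_3$ do not depend on $m$ or $N$.

By Lemma \ref{Lem:Schwarz}, $dH$ has degree $\pm1$ on $\partial\mathcal D$. Fix $m$ large. For all large $N$, the differential $dH_N$ has the same degree, and so it vanishes somewhere in $\mathcal D$. This gives a minimal surface of $\rho\circ\varphi_*^N$ with area at least $\frac12m\varepsilon^2N^2\min_{\mathcal D}H$. Changing the marking by $\varphi^{-N}$ turns it into a minimal surface of $\rho$ with the same area.
\end{proof}

\section{Future Directions}

The example of Section \ref{Sec:Example} relies on characters, which take both signs and change the representation without creating any further singular value gaps. Hitchin representations do not have this freedom. We therefore expect the bound on the rank in Theorem A to be an artifact of the proof.

\begin{conjecture}
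The Labourie map is proper for every adjoint split real simple Lie group.
\end{conjecture}

By Theorem \ref{Thm:Proper}, only representations of aperture at least $3$ remain to be treated. A second question is whether the exceptional set in Theorem A'(2) is empty. This amounts to asking whether a Hitchin representation can have a continuous family of minimal surfaces.

\appendix
\section{Apertures of Weyl Chambers}\label{App:Chambers}

Let $r$ be the real rank of $G$. The types below refer to the restricted root system.

\begin{lemma}[Width of a Chamber]\label{Lem:Chamber}
There are an axis $\xi$ and a number $\kappa_0$ such that $|w|\le\kappa_0\langle\xi,w\rangle$ for all $w\in\fraka^+$, where one can take
\[
\kappa_0^2=\begin{cases}
r&\text{for every root system},\\
1+\frac12\log r&\text{in type }A_r,\\
1+\frac14\log r&\text{in types }B_r,\ C_r,\ BC_r,\\
\frac r{r-1}\big(1+\frac14\log r\big)&\text{in type }D_r.
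\end{cases}
\]
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_r$ be the unit vectors along the edges of $\fraka^+$, and define $\eta$ by $\langle\eta,v_k\rangle=1$ for all $k$. For $w=\sum w_kv_k\in\fraka^+$, the inequality \eqref{Eq:Kostant} gives
\[
|w|\le\sum_kw_k=\langle\eta,w\rangle\le\langle\eta^+,w\rangle.
\]
The opposition involution permutes the $v_k$, so it fixes $\eta$. Hence $-\eta$ lies in the Weyl orbit of $\eta$, and $\xi:=\eta^+/|\eta|$ is an axis. It remains to bound $|\eta|^2$.

Let $M$ be the Gram matrix of the $v_k$. Its diagonal entries equal $1$, and its other entries are at most $1$. The dual basis consists of positive multiples of the simple roots, so the off-diagonal entries of $M^{-1}$ are nonpositive. Therefore
\[
|\eta|^2=\sum_{k,l}(M^{-1})_{kl}\le\sum_{k,l}(M^{-1})_{kl}M_{kl}=r.
\]

In types $A$, $B$, $C$ and $BC$, one has $\langle v_k,v_l\rangle=t_k/t_l$ for $k\le l$. Here $t_k=\sqrt{k/(r+1-k)}$ in type $A_r$, and $t_k=\sqrt k$ in the other types. Put $\beta_k:=t_k/t_{k+1}$. Then $v_1$ and the vectors $(v_{k+1}-\beta_kv_k)/\sqrt{1-\beta_k^2}$ form an orthonormal basis. Since $\frac{1-\beta}{1+\beta}=\tanh(-\frac12\log\beta)\le-\frac12\log\beta$ for $0<\beta<1$, we obtain
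\[
|\eta|^2=1+\sum_{k=1}^{r-1}\frac{1-\beta_k}{1+\beta_k}\le1+\frac12\log\frac{t_r}{t_1}.
\]
The ratio $t_r/t_1$ equals $r$ in type $A_r$ and $\sqrt r$ in the other types.

In type $D_r$, the chamber is $\{x_1\ge\dots\ge x_{r-1}\ge|x_r|\}$. Forgetting $x_r$ maps it to the chamber of type $B_{r-1}$, and multiplies squared lengths by at least $(r-1)/r$. We take the axis found for $B_{r-1}$, extended by zero in the last coordinate.
\end{proof}

\begin{proof}[Proof of Theorem B']
For a Borel Anosov representation, every axis is adapted, so $\kappa(\rho)\le\kappa_0$. If $r\le8$, which covers all the exceptional types, then $\kappa_0^2\le8$. In the classical types with $9\le r\le8\cdot10^6$, we have $\log r<16$, and Lemma \ref{Lem:Chamber} again gives $\kappa_0^2<9$.

A maximal representation into $\mathsf{Sp}_{2n}\R$ is Anosov for the long simple root \cite{BILW05}. The axis $\xi=(1,\dots,1)/\sqrt n$ is adapted to this root. The coordinates of $w\in\fraka^+$ are nonnegative, so $|w|\le\sqrt n\,\langle\xi,w\rangle$. Hence $\kappa(\rho)<3$ for $n\le8$.

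For a projective Anosov representation into $\SL_n\R$, the axis $\xi=(1,0,\dots,0,-1)/\sqrt2$ is adapted. The coordinates of $w\in\fraka^+$ have mean zero and lie in $[w_n,w_1]$. Thus
\[
|w|^2\le\frac n4(w_1-w_n)^2=\frac n2\langle\xi,w\rangle^2,
\]
and $\kappa(\rho)<3$ for $n\le17$.
\end{proof}

\end{document}
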